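\documentclass[12pt,a4paper]{amsart}

\usepackage{amsmath,amssymb}

\def\M{{\mathcal M}}
\def\oM{{\overline{\mathcal M}}}
\def\X{{\mathcal X}}
\def\cO{{\mathcal O}}
\def\cS{{\mathcal S}}
\def\I{{\mathcal I}}
\def\Q{{\mathbb Q}}
\def\C{{\mathbb C}}
\def\In{{\mathsf{In}}}
\def\Bd{{\mathsf{Bd}}}
\DeclareMathOperator*{\Res}{Res}

\newtheorem{proposition}{Proposition}[section]
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{lemma}[proposition]{Lemma}

\title{Odd cohomology of $\M_g$ in degree $g-1$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that $\dim H^{g-1}(\M_g;\Q)\geq\lfloor (g-54)/40\rfloor$ for every even $g$. Thus the moduli space of curves has non-tautological cohomology in a degree smaller than the genus, and its dimension grows at least linearly. The classes come from linear dependencies among the Faber--Zagier relations of codimension $g/2$. We show that these dependencies form a space at least as large as the space of cusp forms of weight $g+2$.
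\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

\subsection{Notations}
We write $\M_{g,n}$ and $\oM_{g,n}$ for the moduli stacks of smooth and of stable complex curves of genus $g$ with $n$ marked points. They carry the classes $\psi_i$, $\lambda_i$, and $\kappa_i=\pi_*\psi_{n+1}^{i+1}$. Unless stated otherwise, cohomology has complex coefficients.

We put $(a)_n=a(a+1)\cdots(a+n-1)$, and $[z^n]f$ is the coefficient of $z^n$ in $f$. For a series $f=1+f_1z+f_2z^2+\cdots$ we give $f_i$ the weight $i$ and set
\begin{equation}\label{eq:Omega}
\Omega(f):=\exp\Big(-\sum_{j\geq1}\kappa_j\,[z^j]\log f\Big)=\sum_{N\geq0}\frac1{N!}\pi_*\prod_{i=1}^N\psi_i\big(1-f(\psi_i)\big),
\end{equation}
where $\pi$ forgets the $N$ points that occur in the product.

\subsection{The first non-tautological classes}
In degrees at most $(2g-2)/3$ the cohomology of $\M_g$ is freely generated by the $\kappa$-classes~\cite{Har,MadWei,Bol,Ran}. On the other hand, the Euler characteristic computed by Harer and Zagier~\cite{HarZag} shows that for large $g$ almost all cohomology classes are not tautological. The Euler characteristic does not locate them, and it is a basic problem to find out how soon after the stable range they begin.

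The first class of odd degree was found by Tommasi~\cite{Tom} in $H^5(\M_4)$; see~\cite{BerWen} for recent computations in small genus. Two constructions work in arbitrarily large genus. One uses graph complexes. Chan, Galatius, and Payne~\cite{ChaGalPay} obtained classes of degree $4g-6$, and Payne and Willwacher~\cite{PayWil1,PayWil2} obtained classes of degree $4g-k$ for many fixed $k$, including the first infinite families of odd degree. The other uses loci of double covers~\cite{Zel,Are} and gives algebraic classes of degree at least $2g-2$. We know of no published infinite family in lower degrees.

We prove in theorem~\ref{thm:main} that for every even $g$
\[
\dim H^{g-1}(\M_g;\Q)\geq\left\lfloor\frac{g-54}{40}\right\rfloor .
\]
The degree $g-1$ is odd, so none of these classes is tautological. Hence for even $g\geq94$ the non-tautological cohomology begins below the genus. We do not address whether it can begin in a still smaller degree.

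\subsection{Dependencies among the Faber--Zagier relations}\label{sec:FZ}
Let
\[
\mathbf B_0=\sum_{i\geq0}\frac{(6i)!}{(2i)!\,(3i)!}(-z)^i,\qquad
\mathbf B_1=\sum_{i\geq0}\frac{1+6i}{1-6i}\,\frac{(6i)!}{(2i)!\,(3i)!}(-z)^i,
\]
and let $F=(1+q_3z+q_6z^2+\cdots)\mathbf B_0+(q_1+q_4z+\cdots)\mathbf B_1$. For a partition $\pi$ with no part congruent to $2$ modulo $3$, let $FZ_\pi$ be the coefficient of $q^\pi$ in the codimension $d$ part of $F(0)^{2-2g}\,\Omega(F/F(0))$. We call $\pi$ \emph{admissible} if $g-1+|\pi|-3d$ is negative and even. The Faber--Zagier relations, proved by Pandharipande and Pixton~\cite{PanPix}, say that $FZ_\pi$ vanishes on $\M_g$ for all admissible $\pi$.

These polynomials in the $\kappa$-classes can be linearly dependent. For $g=24$ and $d=12$ there are $41$ admissible partitions, and Faber's Gorenstein conjecture~\cite{Fab} requires exactly $41$ relations. However, computer calculations show that the span has dimension $40$. This is the first of the ``missing relations'', see~\cite{PanPix,Pix}.

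Theorem~\ref{thm:FZ} explains this dependency and extends it to all even genera. For $d=g/2$, the space of linear dependencies among the admissible $FZ_\pi$ has dimension at least $\dim S_{g+2}$, where $S_{g+2}$ is the space of cusp forms of weight $g+2$ for $SL_2(\mathbb Z)$. Cusp forms enter only through their dimension.

\subsection{Residues of relations}
The Faber--Zagier relations extend to $\oM_g$ as Pixton's relations, proved in~\cite{PanPixZvo}. A dependency among the former therefore gives a relation among boundary classes. Its component on a boundary divisor is the residue of an odd class on $\M_g$. This is the mechanism of Deligne's weight spectral sequence, also used in~\cite{PayWil1,BerWen}. There are two things to do: construct dependencies, and show that their boundary components are not zero.

For the first, we follow Janda~\cite{Jan} in viewing the relations as a cancellation of poles when two critical points of a function collide. We introduce a family of functions built from quartic polynomials, and a residue on its base that annihilates the whole interior part of the relation. This residue takes values in the cokernel of a vector field $\Xi$. The field $\Xi$ is a form of the generalized Chazy equation, whose connection with binary forms is classical~\cite{Cha,ClaOlv}. Our family involves a M\"obius transformation of critical values. A related structure appears in Romano's work on tri-Hamiltonian Frobenius manifolds~\cite{Rom}, which we do not use.

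For the second, we evaluate the boundary component using homological stability on one side of the node and Faber's formula for $\lambda_h\lambda_{h-1}$-integrals on the other. The result is the integral of a real polynomial, which we arrange to have constant sign.

\subsection{Organization of the paper}
Section~2 contains everything that concerns moduli spaces. Section~3 defines the family and the residue. In section~4 we prove the two theorems. Four lemmas of section~3 are explicit calculations, and their proofs are collected in section~\ref{sec:lemmas}.

\section{Relations and their boundary terms}

In this section we write Pixton's relations with coefficients in a family and evaluate one of their boundary terms. Throughout, $g=2d$ and $1\leq h<d$.

\subsection{Odd classes}
Let $\X\subset\oM_g$ be the open substack that consists of $\M_g$ and the smooth divisor $\Delta=\M_{g-h,1}\times\M_{h,1}$. Let $\iota\colon\Delta\to\X$ be the inclusion. The Gysin sequence
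\begin{equation}\label{eq:Gysin}
H^{g-1}(\M_g)\longrightarrow H^{g-2}(\Delta)(-1)\stackrel{\iota_*}{\longrightarrow}H^g(\X)
\end{equation}
is an exact sequence of mixed Hodge structures. So it is enough to find many tautological classes in the kernel of $\iota_*$.

\subsection{Two colliding critical points}\label{sec:collide}
Let $\cO$ be the ring of power series in $\sigma$ over an integral $\C$-algebra, and let $x=\sigma y^2+y^3+O(y^4)\in\cO[[y]]$. This function has two critical points, $y_+=0$ and $y_-=-2\sigma/3+O(\sigma^2)$. Since $Y^3/3-\epsilon Y$ is a versal unfolding, there is a coordinate $Y$ in which
\[
x=Y^3/3-w^2Y+\mathrm{const},\qquad Y(y_\pm)=w_\pm:=\pm w,\qquad w\in\sigma\cO^\times.
\]
For a form $\eta\in\cO[[y,z]]\,dy$ and $i=\pm$, define $\langle\eta\rangle_i\in\cO[\sigma^{-1}][[z]]$ by the formal Gaussian expansion at $y_i$:
\[
\int e^{-(x-x(y_i))/z}\,\eta=(\pi z/w_i)^{1/2}\,\langle\eta\rangle_i(z).
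\]
The Airy expansions read
\[
\langle dY\rangle_i=\mathbf B_0\big(-z/576w_i^3\big),\qquad \langle YdY\rangle_i=w_i\mathbf B_1\big(-z/576w_i^3\big).
\]
Integration by parts shows that $z\,dH$ and $H\,dx$ have the same expansions for any function $H$.

Fix a form $\omega\in\cO[[y,z]]^\times dy$, and put
\[
F_i=\langle\omega\rangle_i,\qquad f_i=F_i/F_i(0),\qquad s_i=w_i/F_i(0)^2.
\]
The Gaussian expansion of $\omega$ is then $(\pi z/s_i)^{1/2}f_i(z)$, so $s_i$ and $f_i$ can be computed in any coordinate. Note that $F_i(0)$ is a unit and that $[z^M]f_i\in\sigma^{-3M}\cO$. Define
\begin{align*}
E_{ij}(z,z')&=\frac{w_i+w_j-\langle dY\rangle_i(z)\langle YdY\rangle_j(z')-\langle YdY\rangle_i(z)\langle dY\rangle_j(z')}{z+z'},\\
\In&=\Big[\sum_is_i^{g-1}\Omega(f_i)\Big]_d,\\
\Bd&=\frac12\Big[\sum_{i,j}\frac{s_i^{g-h-1}s_j^{h-1}}{F_i(0)F_j(0)}\,\big(\Omega(f_i)\otimes\Omega(f_j)\big)\,E_{ij}(\psi',\psi'')\Big]_{d-1}.
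\end{align*}
Here $[\,\cdot\,]_e$ is the part of codimension $e$. The class $\In$ lives on $\X$, the class $\Bd$ lives on $\Delta$, and $\psi',\psi''$ are the $\psi$-classes of the two factors of $\Delta$.

\begin{proposition}\label{prop:relation}
The class $\In+\iota_*\Bd$ has no pole at $\sigma=0$, that is, it lies in $H^g(\X)\otimes\cO$.
\end{proposition}

\begin{proof}
For $a_1,\dots,a_N\in\{0,1\}$, consider the following sum over stable graphs of genus $g$ with $N$ legs and with a sign at each vertex. A vertex of genus $\gamma$ and sign $i$ carries $w_i^{\gamma-1}\Omega(\langle dY\rangle_i)$. The leg $l$ at such a vertex carries $\langle Y^{a_l}dY\rangle_i(\psi_l)$. An edge carries $E_{ij}/2$. We divide by the number of automorphisms and push forward to $\oM_{g,N}$.

The codimension $e$ part of this sum is
\[
2(-576)^{-e}\,w^{g-1+\sum a_l-3e}\,\mathcal R^e_{g,(a_1,\dots,a_N)}
\]
in the notation of~\cite{PanPixZvo}. Theorem~1 of that paper says that $\mathcal R^e_{g,(a_1,\dots,a_N)}=0$ whenever the exponent of $w$ is negative. So the sum has coefficients in $\C[w]$.

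Integrating by parts, we may replace $\omega$ by $(G_0(z)+G_1(z)Y)\,dY$ with $G_0,G_1\in\cO[[z]]$. Multiplying $\omega$ by a unit of $\cO$, we may assume $G_0(0)=1$. Now insert $\psi_l(1-G_0(\psi_l)-G_1(\psi_l)Y)$ multilinearly at every leg, forget the legs, divide by $N!$, and sum over $N$. The sum converges $\sigma$-adically in each codimension, and it has no pole.

A vertex of genus $0$ with at most two half-edges of edges contributes zero, because each of its legs carries a $\psi$-class and there are more legs than its dimension. At any other vertex, of genus $\gamma$ and with $b$ half-edges of edges, equation~\eqref{eq:Omega} and the dilaton equation give $w_i^{\gamma-1}F_i(0)^{2-2\gamma-b}\Omega(f_i)$. Only two graphs meet $\X$, and they give $\In$ and $\iota_*\Bd$.
\end{proof}

\subsection{Evaluation of the boundary term}
We use two known results. The first is stability: $H^*(\M_{\gamma,1})$ agrees with $\C[\psi,\kappa_1,\kappa_2,\dots]$ in degrees at most $(2\gamma-2)/3$, see~\cite{Har,MadWei,Bol,Ran}. The second is Faber's intersection number formula~\cite{GetPan,Giv,LiuXu,BurSha}. There is a constant $C\neq0$, depending only on $h$, such that
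\begin{equation}\label{eq:Faber}
\int_{\oM_{h,1+N}}\lambda_h\lambda_{h-1}\prod_{l=0}^N\psi_l^{d_l}=C\,\frac{(2h-2+N)!}{\prod_{l=0}^N(2d_l-1)!!}
\end{equation}
whenever $d_0\geq0$, $d_1,\dots,d_N\geq1$, and $\sum d_l=h-1+N$. Here $(-1)!!=1$; the case $d_0=0$ is stated in~\cite[Section~4.1]{BurSha}. The class $\lambda_h\lambda_{h-1}$ vanishes on the boundary of $\oM_{h,1}$, so integration against it is well defined on the tautological cohomology of $\M_{h,1}$.

Replacing $z\,dH$ by $H\,dx$ repeatedly, with $H$ vanishing at $Y=0$, turns $\omega$ into a form $\omega_0\in\cO[[Y]]^\times dY$ with the same expansions. The process converges in the $(\sigma,Y)$-adic topology. The function $x$ takes the same value at $Y=w_i$ and $Y=-2w_i$. We put
\[
\beta_i=\int_{-2w_i}^{w_i}\omega_0\ \in\ \sigma\cO^\times.
\]

\begin{proposition}\label{prop:test}
Let $n=d-h$ satisfy $2n\leq d-1$, and let $\Phi$ be a polynomial of weight $n$ in the coefficients of a series $f$. There are a linear functional $T$ on $H^{g-2}(\Delta)$ and a polynomial $\Phi'$ of weight $d$ such that
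\[
T(\Bd)\equiv\sum_{i=\pm}\Big(s_i^{g-h-1}\beta_i^{-2h}\,\Phi(f_i)+s_i^{g-1}\Phi'(f_i)\Big)\pmod{\cO}.
\]
\end{proposition}

\begin{proof}
The assumption says that $3n\leq g-h-1$. By stability there is a functional on $H^{2n}(\M_{g-h,1})$ that vanishes on multiples of $\psi$ and sends $[\Omega(f)]_n$ to $\Phi(f)$. On $H^{2h-2}(\M_{h,1})$ take any extension of $\int\lambda_h\lambda_{h-1}$. Up to a non-zero constant, $T$ is the tensor product of these two functionals.

Near $w_j$ choose a coordinate $v$ with $x=x(y_j)+v^2$. Then $\langle v^{2e}dv\rangle_j=w_j^{1/2}(1/2)_e\,z^e$, and
\[
\alpha_j:=\int_{-v}^{v}\omega_0=2s_j^{-1/2}\sum_{M\geq0}\frac{[z^M]f_j}{(3/2)_M}\,v^{2M+1}.
\]
Equations~\eqref{eq:Omega} and~\eqref{eq:Faber} and the binomial series give
\[
\int_{\oM_{h,1}}\lambda_h\lambda_{h-1}\Omega(f)\psi^e=\frac{C'}{(1/2)_e}\,[v^{2(h-1-e)}]\Big(\sum_{M\geq0}\frac{[z^M]f}{(3/2)_M}v^{2M}\Big)^{1-2h}
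\]
with $C'\neq0$ independent of $e$. Therefore, for a form $\eta$ regular at $w_j$,
\begin{equation}\label{eq:residue}
\frac{s_j^{h-1}}{F_j(0)}\int_{\oM_{h,1}}\lambda_h\lambda_{h-1}\,\Omega(f_j)\,\langle\eta\rangle_j(\psi)=2^{2h-1}C'\Res_{w_j}\alpha_j^{1-2h}\eta.
\end{equation}

Let $\eta_i=dY/(Y-w_i)^2$. We have
\[
E_{ij}(0,z)=\big(w_i+w_j-\langle(Y+w_i)\,dY\rangle_j\big)/z.
\]
Integration by parts shows that this equals $\langle\eta_i\rangle_j$ for $j\neq i$, and $\langle\eta_i-w_i^{1/2}v^{-2}dv\rangle_i$ for $j=i$. So, up to a non-zero constant, $T(\Bd)$ equals
\begin{equation}\label{eq:TB}
\sum_i\frac{s_i^{g-h-1}\Phi(f_i)}{F_i(0)}\Big(\sum_j\Res_{w_j}\alpha_j^{1-2h}\eta_i-w_i^{1/2}\Res_{w_i}\alpha_i^{1-2h}\frac{dv}{v^2}\Big).
\end{equation}
The last term in the brackets is $F_i(0)s_i^h$ times a polynomial of weight $h$ in the coefficients of $f_i$. It produces $\Phi'$.

For the other term, put
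\[
\Gamma(Y)=\sum_{Y'}\Big(\int_{Y'}^Y\omega_0\Big)^{1-2h},
\]
where $Y'$ runs over the two other solutions of $x(Y')=x(Y)$. Each integral is a unit times $Y-Y'$, and $\prod_{Y'}(Y-Y')=3(Y^2-w^2)$. Hence $(Y^2-w^2)^{2h-1}\Gamma\in\cO[[Y]]$, and so $\sum_j\Res_{w_j}\Gamma\eta_i\in\cO$.

Near $w_j$, one summand of $\Gamma$ is $\alpha_j^{1-2h}$. The other is regular, and for it $Y'=-2w_j$ and $dY'/dY=0$ at $Y=w_j$. Its derivative at $w_j$ is thus $(1-2h)F_j(0)\beta_j^{-2h}$. It follows that
\[
\sum_j\Res_{w_j}\alpha_j^{1-2h}\eta_i\equiv(2h-1)F_i(0)\beta_i^{-2h}\pmod{\cO}.
\]
Finally, $s_i^{g-h-1}\Phi(f_i)\in\cO$ because $3n\leq g-h-1$. Substituting into~\eqref{eq:TB} and rescaling $T$ completes the proof.
\end{proof}

\section{A family of quartics and a residue}

We now choose $x$ and $\omega$, and construct a linear map on $\cO[\sigma^{-1}]$ that annihilates both $\cO$ and the coefficients of $\In$.

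\subsection{A ring of polynomials}
Let $R=\C[U_1,U_2,U_3]$. We grade $R[L]$ by giving $U_i$ weight $i$ and $L$ weight $1$. With $U_0=1$, put
\[
K(\rho)=1+K_1\rho+K_2\rho^2+K_3\rho^3:=\sum_{i=0}^3U_i\rho^i(1+L\rho)^{3-i}.
\]
Thus $(L,K_1,K_2,K_3)$ is another system of coordinates. Define
\begin{gather*}
\mu=K_2-L^2,\qquad\delta=2K_3-L\mu=LU_2+2U_3,\\
e_M=[\rho^M]\,K(\rho)^{M-1/2}(1+L\rho),
\end{gather*}
and let $\cS\subset R[L]$ be the subalgebra generated by $e_1,e_2,\dots$. We also need
\begin{gather*}
\Xi=-5U_2\frac{\partial}{\partial U_1}-(12U_3+2U_1U_2)\frac{\partial}{\partial U_2}+(U_2^2-8U_1U_3)\frac{\partial}{\partial U_3},\\
\Theta=U_2^3-4U_1U_2U_3+8U_3^2.
\end{gather*}
The field $\Xi$ raises weights by one. Its divergence is $-10U_1$, and $\Xi\Theta=-10U_1\Theta$. So $\Xi$ preserves the form $dU/\Theta$, where $dU=dU_1\wedge dU_2\wedge dU_3$.

\begin{lemma}\label{lemma:ring}
We have $\delta^2R[L]\subset\cS$. For every $\Phi\in\cS$, the polynomial $U_2\,\partial_L\Phi+\Xi\Phi$ is divisible by $\delta$.
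\end{lemma}

\begin{proof}
Put $X=\rho/K$ and $X'=\rho/(1-L\rho)^2$. Then
\[
e_M=-2\Res X^{1/2-M}\,d(X'^{-1/2})=(1-2M)\,[X^M](X/X')^{1/2}.
\]
Hence the coefficients of
\[
1/X-1/X'=K_1+2L+\mu\rho+K_3\rho^2,
\]
as a series in $X'$, lie in $\cS$. By Lagrange inversion, the coefficient of $X'^{\,n+1}$ is a non-zero multiple of $b_n=3L^n\mu-nL^{n-1}\delta$. Now
\[
b_1b_{n+1}-b_0b_{n+2}=(n+1)\,\delta^2L^n,\qquad\delta^{i+1}L^n=b_0\,\delta^iL^{n+1}-b_1\,\delta^iL^n.
\]
So $\cS$ contains $\delta^iL^n$ for all $i\geq2$ and $n\geq0$. It also contains $K_1+2L$ and $\mu$. Since $R[L]=\C[K_1+2L,\mu,\delta,L]$, the first claim follows.

Consider the derivation
\[
V=\partial_L-5\,\partial_{U_1}+(6L-2U_1)\,\partial_{U_2}+(4LU_1+U_2)\,\partial_{U_3}.
\]
We have $U_2V\equiv U_2\partial_L+\Xi$ modulo $\delta$. Also $VK=-2\rho+2L\rho^2+2\mu\rho^3$, which gives
\[
(1+L\rho)\,VK=-2\rho\,(K-\rho\,\partial_\rho K+\delta\rho^3).
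\]
Therefore $Ve_M\equiv2\Res d(\rho^{1-M}K^{M-1/2})=0$ modulo $\delta$. This proves the second claim.
\end{proof}

\subsection{The family}\label{sec:family}
Given a quartic polynomial $u(y)$, a linear polynomial $\ell(y)$, and a parameter $k$, put
\begin{equation}\label{eq:data}
P=1+ku,\qquad x=\frac uP,\qquad\omega=\frac{\ell\,dy}{P}\sum_{n\geq0}\frac{(1/4)_n(-1/4)_n}{n!}(kPz)^n.
\end{equation}
Choose a critical point of $u$. In the coordinate $y$ centred at it, write
\[
u=u_0+\sigma y^2+ay^3+cy^4,\qquad\ell=\ell_0(1+\tau y),\qquad P_0=1+ku_0.
\]
We attach to this critical point the quantities
\begin{equation}\label{eq:LK}
\begin{gathered}
s=\frac{\sigma}{\ell_0^2},\qquad r=\frac{P_0^2}{\sigma\ell_0^4},\qquad L=r(a^2-2\sigma a\tau),\\
K(\rho)=(1+ra^2\rho)^2\big(1+r(a^2-4\sigma c)\rho\big)+\frac{rk\sigma^3}{P_0}\,\rho.
\end{gathered}
\end{equation}
They determine values of the $U_i$ and the $e_M$.

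\begin{lemma}\label{lemma:expansion}
The Gaussian expansion of $\omega$ at the chosen point is $(\pi z/s)^{1/2}f(z)$, where
\[
f(z)=\sum_{M\geq0}\frac{(1/4)_M(3/4)_M}{(1/2)_M}\,e_M\,\Big(\frac z{s^2}\Big)^M.
\]
\end{lemma}

From now on we apply section~\ref{sec:collide} to~\eqref{eq:data} with
\[
\cO=\C[\tau,c^{\pm1},k][[\sigma]],\qquad u=\sigma y^2+y^3+cy^4,\qquad\ell=1+\tau y.
\]
Values at $y_-$ carry the subscript $-$. Values at $y_+=0$ carry the subscript $+$ or none. We have $s_+=\sigma$, $L=\sigma^{-1}-2\tau$, and
\begin{gather*}
U_1=6\tau-4c+k\sigma^2,\qquad U_2=12\tau^2-16\tau c-2k\sigma(1-2\tau\sigma),\\
U_3=8\tau^3-16\tau^2c+k(1-2\tau\sigma)^2.
\end{gather*}
There are unique $m,p,\nu\in\cO$, congruent to $2\tau,4c,k$ modulo $\sigma$, such that
\begin{equation}\label{eq:mpnu}
U_1=3m-p,\qquad U_2=3m^2-2mp,\qquad U_3=m^3-m^2p+\nu.
\end{equation}
Indeed, $p^2=U_1^2-3U_2$. The element $\nu$ vanishes at $k=0$, so it is a unit times $k$. Thus
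\[
\cO=B[[L^{-1}]],\qquad B:=\C[m,p^{\pm1},\nu]\supset R.
\]
The derivation $\Xi$ extends to $B$ by
\begin{equation}\label{eq:XiB}
\Xi m=m(2p-5m)+\frac{6\nu}p,\qquad\Xi p=-4mp+\frac{18\nu}p,\qquad\Xi\nu=(8p-12m)\nu.
\end{equation}

\subsection{The second critical point}
Three lemmas compare the two critical points.

\begin{lemma}\label{lemma:flow}
There is $\theta\in\sigma\cO$ such that $U_{i,-}=\sum_{n\geq0}\theta^n\,\Xi^n(U_i)/n!$ for $i=1,2,3$.
\end{lemma}

Since $L_-^{-1}\equiv-L^{-1}$ modulo $\sigma^2$, the formulas
\[
\varphi(L)=L_-,\qquad\varphi(b)=\sum_{n\geq0}\frac{\theta^n}{n!}\,\Xi^nb\quad(b\in B)
\]
define a continuous automorphism $\varphi$ of $\cO[\sigma^{-1}]$. It sends $U_i$ to $U_{i,-}$, and by~\eqref{eq:XiB} it preserves the ideal $(\nu)$.

\begin{lemma}\label{lemma:volume}
We have $s_-\delta_-^{-2}\,dL_-\wedge dU_-=s_+\delta^{-2}\,dL\wedge dU$.
\end{lemma}

Put $t=m/p-1$ and $\zeta_i=s_i/\beta_i^2$. Let $Z=4L/p+\cdots\in B((L^{-1}))$ be the solution of $L+m=p(Z+1)^2/4Z$.

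\begin{lemma}\label{lemma:zeta}
Modulo $\nu$ we have $\zeta_-\equiv\varphi(\zeta_+)$ and
\[
\zeta_+\equiv\frac p4\cdot\frac{Z(Z+1)^2}{(Z-t)^2}.
\]
\end{lemma}

\subsection{The residue}
Let $A=B[U_2^{-1}]$. Then $\delta$ is invertible in $A((L^{-1}))$, and we define
\[
\I\colon\cO[\sigma^{-1}]\to A/\Xi A,\qquad\I(G)=\Theta\cdot[L^{-1}]\frac G{\delta^2}.
\]

\begin{proposition}\label{prop:residue}
The map $\I$ vanishes on $\cO$ and on $\cS$. For every $G\in\cO[\sigma^{-1}]$,
\begin{equation}\label{eq:symmetry}
\I\Big(\frac{s_+}{s_-}\,\varphi(G)\Big)=\I(G).
\end{equation}
\end{proposition}

\begin{proof}
For $G\in\cO$ we have $G/\delta^2=O(L^{-2})$, so $\I(G)=0$.

Let $\Phi\in\cS$, and let $L_0=-2U_3/U_2$ be the zero of $\delta$. Then $\I(\Phi)$ is the class of $\Theta U_2^{-2}(\partial_L\Phi)(L_0)$. By lemma~\ref{lemma:ring},
\[
\Xi\big(\Phi(L_0)\big)=(\Xi L_0-U_2)\,(\partial_L\Phi)(L_0)=-3\,\Theta U_2^{-2}(\partial_L\Phi)(L_0).
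\]
Hence $\I(\Phi)=0$.

To prove~\eqref{eq:symmetry}, consider the exterior algebra over $A((L^{-1}))$ on two closed generators $\vartheta$ and $dL$, with the differential $\partial H=\Xi H\cdot\vartheta+\partial_LH\cdot dL$. The coefficient of $L^{-1}\vartheta\wedge dL$ identifies its second cohomology with $A/\Xi A$.

Extend $\varphi$ to this algebra by $\varphi(\vartheta)=\vartheta+\partial\theta$ and $\varphi(dL)=\partial L_-$. Then $\varphi$ commutes with $\partial$, because $\partial\varphi(b)=\varphi(\Xi b)(\vartheta+\partial\theta)$ for $b\in A$. The forms $b\,\vartheta\wedge dL/L$ span the second cohomology. Since $\theta=O(L^{-1})$ and $L_-/L=-1+O(L^{-1})$, the map $\varphi$ changes such a form by $O(L^{-2})\,\vartheta\wedge dL$. So $\varphi$ acts as the identity on the second cohomology.

We have $\varphi(\vartheta\wedge dL)=\mathcal J\,\vartheta\wedge dL$, where
\[
\mathcal J=(1+\Xi\theta)\,\partial_LL_--\partial_L\theta\cdot\Xi L_-.
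\]
The flow of $\Xi$ preserves $dU/\Theta$. By lemma~\ref{lemma:flow} this gives $dU_-/\Theta_-=(dU+d\theta\wedge i_\Xi dU)/\Theta$, and therefore
\[
dL_-\wedge dU_-/\Theta_-=\mathcal J\,dL\wedge dU/\Theta.
\]
Lemma~\ref{lemma:volume} now says that $s_-\Theta_-\delta_-^{-2}\mathcal J=s_+\Theta\delta^{-2}$. Thus
\[
\varphi\big(G\,\Theta\delta^{-2}\,\vartheta\wedge dL\big)=\frac{s_+}{s_-}\,\varphi(G)\,\Theta\delta^{-2}\,\vartheta\wedge dL,
\]
and~\eqref{eq:symmetry} follows on taking cohomology classes.
\end{proof}

By lemma~\ref{lemma:expansion}, a polynomial $\Phi$ of weight $n$ in the coefficients of $f$ determines an element $\widehat\Phi\in\cS$ of weight $n$ with
\begin{equation}\label{eq:hat}
\Phi(f_+)=s_+^{-2n}\,\widehat\Phi,\qquad\Phi(f_-)=s_-^{-2n}\,\varphi(\widehat\Phi).
\end{equation}
Every element of $\cS$ of weight $n$ arises in this way. For $n=d$, the equality $g=2d$ and proposition~\ref{prop:residue} give
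\begin{equation}\label{eq:interior}
\I\Big(s_+\sum_is_i^{g-1}\Phi(f_i)\Big)=2\,\I(\widehat\Phi)=0.
\end{equation}

\section{Odd classes and dependencies}

We can now prove the two results stated in the introduction.

\begin{theorem}\label{thm:main}
For every even $g\geq2$,
\[
\dim H^{g-1}(\M_g;\Q)\geq\dim\mathrm{Gr}^W_gH^{g-1}(\M_g;\Q)\geq\left\lfloor\frac{g-54}{40}\right\rfloor.
\]
\end{theorem}

\begin{theorem}\label{thm:FZ}
Let $g=2d$. The linear dependencies among the polynomials $FZ_\pi\in\Q[\kappa_1,\kappa_2,\dots]$ of codimension $d$, with $\pi$ admissible, form a space of dimension at least $\dim S_{g+2}$.
\end{theorem}

We first give a criterion for linear independence in $A/\Xi A$. We apply it to the boundary term to obtain theorem~\ref{thm:main}. Theorem~\ref{thm:FZ} then follows from a dimension count in the same quotient.

\subsection{Independence modulo the image of $\Xi$}
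We use the following observation twice. Suppose that a prime element $b$ does not divide $\Xi b$. If $G$ has a pole along $b=0$, then so does $\Xi G$.

Put $W_j=(1+t)^{4j}(1-t)^{4d-4j}$.

\begin{lemma}\label{lemma:independence}
Let $N<d$. For $j=1,\dots,N$, let $H_j\in B$ satisfy
\[
H_j\equiv\nu^jp^{d+1-3j}h_j(t)\pmod{\nu^{j+1}},\qquad\int_{-1}^1\frac{h_jW_j}{1-t^2}\,dt\neq0,
\]
where $h_j$ is a polynomial. Then $H_1,\dots,H_N$ are linearly independent in $A/\Xi A$.
\end{lemma}

\begin{proof}
Suppose that $\sum\gamma_jH_j=\Xi G$ with $G\in A$, and let $j$ be the smallest index with $\gamma_j\neq0$. By~\eqref{eq:XiB}, neither factor of $U_2=m(3m-2p)$ divides its own derivative, so $G\in B$. Give $m,p,\nu$ the weights $1,1,3$. Passing to homogeneous components, we may assume that $G$ has weight $d$.

Write $G\equiv\nu^ip^{d-3i}q(t)$ modulo $\nu^{i+1}$, with a non-zero polynomial $q$. Equation~\eqref{eq:XiB} gives $\Xi t\equiv p(1-t^2)$ modulo $\nu$. So, modulo $\nu^{i+1}$,
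\begin{align*}
\Xi G&\equiv\nu^ip^{d+1-3i}\big((1-t^2)q'+(8i-4d(1+t))q\big)\\
&=\nu^ip^{d+1-3i}\,\frac{1-t^2}{W_i}\,(W_iq)'.
\end{align*}
In particular $i\leq j$. If $i<j$, then $W_iq$ is constant, which is impossible since $W_i(1)=0$. If $i=j$, then $\gamma_j$ times the integral in the statement equals $\int_{-1}^1(W_jq)'\,dt=0$. This is again a contradiction.
\end{proof}

\subsection{The odd classes}

\begin{proof}[Proof of theorem~\ref{thm:main}]
Put $n=\lfloor(d-1)/2\rfloor$, $h=d-n$, and
\[
N=\lfloor(n-13)/10\rfloor=\lfloor(g-54)/40\rfloor.
\]
We may assume $N\geq1$. Consider the tensor
\[
\mathsf b=\I(s_+\Bd)\in H^{g-2}(\Delta)\otimes A/\Xi A.
\]
Equation~\eqref{eq:interior} gives $\I(s_+\In)=0$. Hence $\iota_*\mathsf b=0$ by propositions~\ref{prop:relation} and~\ref{prop:residue}. Contracting $\mathsf b$ with functionals on $A/\Xi A$ gives tautological classes in the kernel of $\iota_*$. They have weight $g$ in~\eqref{eq:Gysin}. So it suffices to show that $\mathsf b$ has rank at least $N$. We do this by finding functionals $T_1,\dots,T_N$ on $H^{g-2}(\Delta)$ such that the $T_j(\mathsf b)$ are linearly independent.

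Let $D\in R$ be the discriminant of $X^3-U_1X^2+U_2X-U_3$. By~\eqref{eq:mpnu}, $D=4p^3\nu-27\nu^2$. Modulo $\nu$ we have
\begin{gather*}
K_1\equiv\tfrac p4\big(3(Z+Z^{-1})+2\big),\qquad U_1^2-3U_2=p^2,\\
2U_1^3-9U_1U_2+27U_3\equiv-2p^3.
\end{gather*}
Fix $j$ with $1\leq j\leq N$, and let $q$ be a polynomial of degree at most $4j+5$, to be chosen below. Since $n-6-6j\geq4j+7$, these congruences show that there is $\Psi\in R[L]$ of weight $n-6-6j$ with
\[
\Psi\equiv p^{n-6-6j}\,q(Z+Z^{-1})\pmod\nu.
\]
By lemma~\ref{lemma:ring}, $\delta^2D^j\Psi=\widehat\Phi$ for a polynomial $\Phi$ of weight $n$. Let $T_j$ be the functional that proposition~\ref{prop:test} attaches to $\Phi$. Using~\eqref{eq:hat}, \eqref{eq:interior}, and $g-2n=2h$, we get
\[
T_j(\mathsf b)=\I\Big(\zeta_+^h\,\widehat\Phi+\frac{s_+}{s_-}\,\zeta_-^h\,\varphi(\widehat\Phi)\Big).
\]
By~\eqref{eq:symmetry} this is the class of
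\[
H_j=\Theta D^j\cdot[L^{-1}]\Big(\Psi\,\big(\zeta_+^h+\varphi^{-1}(\zeta_-)^h\big)\Big)\in\nu^jB.
\]

We compute the leading term of $H_j$. Modulo $\nu$,
\[
\Theta\equiv m^5(2p-m)=p^6(1+t)^5(1-t).
\]
We use lemma~\ref{lemma:zeta} and take the residue in the variable $Z$, with $dL=p(Z^2-1)\,dZ/4Z^2$. Put
\[
\Pi(Z)=Z^{h-2}(Z+1)^{2h}(Z^2-1)\,q(Z+Z^{-1}).
\]
This is a polynomial, because $4j+5\leq h-2$. The coefficient of $Z^{-1}$ in $\Pi(Z)(Z-t)^{-2h}$ is $\Pi^{(2h-1)}(t)/(2h-1)!$. So $H_j$ has the form required in lemma~\ref{lemma:independence}, and $h_j$ is a non-zero constant times $(1+t)^5(1-t)\,\Pi^{(2h-1)}(t)$.

Put $W=(1+t)^{4j+4}(1-t)^{4d-4j}$. Up to a non-zero constant, the integral in lemma~\ref{lemma:independence} is
\begin{equation}\label{eq:integral}
\int_{-1}^1\Pi^{(2h-1)}\,W\,dt=-\int_{-1}^1\Pi\,W^{(2h-1)}\,dt.
\end{equation}
There are no boundary terms, since $\Pi$ vanishes to order at least $2h+1$ at $-1$, and $W$ vanishes to order $4d-4j>2h$ at $1$.

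We have $W^{(2h-1)}=(1-t)^{4d-4j-2h+1}J(t)$, where $J$ is a real polynomial of degree $4j+4$. By Rolle's theorem all roots of $J$ lie in $[-1,1]$. Hence $J^*(t)=t^{4j+4}J(1/t)$ has no zeros in $(-1,1)$. Let $e\in\{0,1\}$ have the parity of $h$, and define $q$ by
\[
q(Z+Z^{-1})=J(Z)\,J(Z^{-1})\,(Z+Z^{-1})^e.
\]
Its degree is at most $4j+5$. The integrand on the right of~\eqref{eq:integral} becomes
\[
t^{h-e-4j-6}\,(1+t^2)^e\,(1+t)^{2h}\,(t^2-1)\,(1-t)^{4d-4j-2h+1}\,J^*(t)\,J(t)^2.
\]
The exponent of $t$ is even, so this non-zero polynomial does not change sign on $(-1,1)$. Its integral is not zero. By lemma~\ref{lemma:independence}, the elements $T_1(\mathsf b),\dots,T_N(\mathsf b)$ are linearly independent.
\end{proof}

\subsection{The dependencies}

\begin{proof}[Proof of theorem~\ref{thm:FZ}]
Regard the $\kappa_i$ in $\In$ as free variables. Replace $\omega$ by $(G_0+G_1Y)\,dY$, as in the proof of proposition~\ref{prop:relation}, and expand in the coefficients of $G_0/G_0(0)$ and $G_1/G_0(0)$. The term indexed by $\pi$ contains the factor $\sum_iw_i^{g-1+|\pi|-3d}$. It vanishes or lies in $\cO$ unless $\pi$ is admissible. Therefore
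\[
\In\equiv\sum_{\pi\ \mathrm{admissible}}\gamma_\pi\,FZ_\pi\pmod{\cO[\kappa_1,\kappa_2,\dots]}
\]
for some $\gamma_\pi\in\cO[\sigma^{-1}]$. By~\eqref{eq:interior}, $\sum_\pi FZ_\pi\otimes\I(s_+\gamma_\pi)=0$. So the space of dependencies has dimension at least $\dim\mathcal V$, where $\mathcal V\subset A/\Xi A$ is the span of the $\I(s_+\gamma_\pi)$.

Now let $\Phi$ be a rational function of weight $d$ in the coefficients of $f$, with a homogeneous denominator that does not vanish at $f=\mathbf B_0$. The same expansion applies to $\sum_is_i^{g-1}\Phi(f_i)$, with the same $\gamma_\pi$ and with numbers in place of the $FZ_\pi$. By~\eqref{eq:hat} and~\eqref{eq:symmetry} we get $\I(\widehat\Phi)\in\mathcal V$.

Let $H\in R_{d-5}$, where the subscript denotes the weight. By lemma~\ref{lemma:ring} and its proof, $\delta^2HL$ and $\mu$ lie in $\cS$. The series $\mathbf B_0$ corresponds, up to rescaling $z$, to $\tau=c=k=0$, where $\mu=2L^2\neq0$. So we may take $\widehat\Phi=\delta^2HL/\mu$, and then $\I(\widehat\Phi)=\Theta H/2$. Thus $\mathcal V$ contains the image of $\Theta R_{d-5}$ in $A/\Xi A$.

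Suppose that $\Theta H=\Xi G$ with $G\in A$. Average $G$ over the involution of $A$ that fixes $R$ and sends $p$ to $-p$. Neither $U_2$ nor $p^2=U_1^2-3U_2$ divides its own derivative in $R$, so we may assume $G\in R_d$. The irreducible surface $\Theta=0$ is parametrized by
\[
(U_1,U_2,U_3)=\big(e-5l,\ -2l(e-4l),\ l^2(e-4l)\big),
\]
and in these parameters $\Xi=U_2\,\partial_l$. Hence on this surface $G=\gamma e^d$ for a constant $\gamma$. The parameters $(e,l)=(1,0)$ and $(-4,-1)$ give the same point, so $\gamma=0$. This shows that $G\in\Theta R_{d-6}$. Consequently
\[
\dim\mathcal V\geq\dim R_{d-5}-\dim R_{d-6}=\#\{(i,j)\in\mathbb Z_{\geq0}^2:\ 2i+3j=d-5\}.
\]
The right-hand side is the dimension of the space of modular forms of weight $2d-10$, which equals $\dim S_{g+2}$.
\end{proof}

\subsection{Proofs of lemmas~\ref{lemma:expansion}--\ref{lemma:zeta}}\label{sec:lemmas}
In these proofs $\sigma,a,c,\ell_0,\tau,P_0$ refer to an arbitrary critical point, as in~\eqref{eq:LK}.

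\begin{proof}[Proof of lemma~\ref{lemma:expansion}]
First let $k=0$. The Gaussian moments $(1/2)_i(z/\sigma)^i$ of $y^{2i}$ give
\begin{align*}
\sigma^{3M}[z^M]f={}&\sum_{i+n=M}\frac{(1/2)_{2M+i}\,a^{2i}(-\sigma c)^n}{(2i)!\,n!}\\
&-\sigma a\tau\sum_{i+n=M-1}\frac{(1/2)_{2M+i}\,a^{2i}(-\sigma c)^n}{(2i+1)!\,n!}.
\end{align*}
On the other hand, the substitution $r\rho=X/(1-a^2X)$ in the residue that defines $e_M$ gives
\[
r^{-M}e_M=[X^M]\,(1-a^2X)^{-2M-1/2}(1-4\sigma cX)^{M-1/2}(1-2\sigma a\tau X).
\]
Multiply this by $(1/4)_M(3/4)_M/(1/2)_M=4^{-M}(1/2)_{2M}/(1/2)_M$ and expand the binomials. The result agrees with the previous formula term by term. Since $r/s^2=P_0^2/\sigma^3$, this proves the case $k=0$.

For general $k$, write $u=u_0+v^2$, $X=x-u_0/P_0$, and $b=kP_0$. Then $v^2=P_0^2X/(1-bX)$ and $P=P_0/(1-bX)$. Expand $\ell\,dy$ in the forms $v^i\,dv$. Odd $i$ contribute nothing. Passing to the variable $X$, we see that the contribution of $v^{2j}dv$ is its value at $k=0$ multiplied by
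\[
P_0^{2j}\sum_{N\geq0}(bz)^N\sum_{n+i=N}\frac{(1/4)_n(-1/4)_n\,(j+n+1/2)_i\,(j+1/2)_i}{n!\,i!}.
\]
The inner sum equals
\[
\frac{(j+1/2)_N^2}{N!}\;{}_3F_2\Big(\begin{matrix}1/4,\ -1/4,\ -N\\ j+1/2,\ 1/2-j-N\end{matrix};1\Big)=\frac{(j+1/4)_N\,(j+3/4)_N}{N!}
\]
by the Pfaff--Saalsch\"utz formula. Put $\widetilde f(z)=\sum_Mz^M\,[z^M]f/((1/4)_M(3/4)_M)$. We have shown that
\[
\widetilde f(z)=e^{bz}\,\widetilde f\big|_{k=0}(P_0^2z).
\]
Replacing $K$ by $K+\gamma\rho$ replaces $e_M$ by $\sum_N\binom{M-1/2}N\gamma^Ne_{M-N}$. That is, it multiplies $\sum_Me_Mz^M/(1/2)_M$ by $e^{\gamma z}$. For $\gamma=rk\sigma^3/P_0$ we have $\gamma/s^2=b$, and the lemma follows.
\end{proof}

\begin{proof}[Proof of lemma~\ref{lemma:flow}]
Write $P_{(j)}=P^{(j)}(y)/j!$. The polynomial
\[
O=\big(8P^2P_{(3)}-4PP_{(1)}P_{(2)}+P_{(1)}^3\big)/k
\]
is a multiple of the sextic covariant of the quartic $P$. At a critical point,
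\begin{equation}\label{eq:sextic}
\frac O{4P_0}=2P_0a+2(4P_0c-k\sigma^2)y-5k\sigma ay^2-5ka^2y^3-10kacy^4+\cdots.
\end{equation}
The fourth transvectant of $O$ with itself vanishes:
\begin{equation}\label{eq:transvectant}
5\,OO''''-10\,O'O'''+6\,O''^2=0.
\end{equation}
This is classical. It also follows from~\eqref{eq:sextic}, since the identity is covariant and a general point can be made critical by a M\"obius substitution.

Let $\xi$ be a coordinate with $d\xi=dy/\ell^2$, and put $Q=O/4\ell^6$. As a polynomial in $\xi$, this is a M\"obius transform of the sextic $O/4$, so it satisfies~\eqref{eq:transvectant} too. With primes now denoting $\xi$-derivatives, put
\[
\widetilde U_1=-Q'/2,\qquad\widetilde U_2=QQ''/10,\qquad\widetilde U_3=-Q^2Q'''/120.
\]
Differentiating and using~\eqref{eq:transvectant}, we find $Q\,\partial_\xi\widetilde U_i=(\Xi U_i)(\widetilde U)$. So $\widetilde U$ is an integral curve of $\Xi$, with time form $d\xi/Q$.

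We claim that $\widetilde U_i=U_i$ at each critical point. The $\widetilde U_i$ depend only on the vector field $Q\,\partial_\xi$ and on $\xi$ up to affine changes. Put $b=2\sigma a\tau$ and $y=2\sigma aX/(1-bX)$. Then $\xi=\mathrm{const}+2\sigma aX/\ell_0^2$, and
\[
Q\,\partial_\xi=r\,(1-bX)^6\,\frac{O(y)}{O(0)}\,\partial_X=:r\,(1-2v_1X+5v_2X^2-20v_3X^3+\cdots)\,\partial_X.
\]
Thus $\widetilde U_i=r^iv_i$ at the critical point. For $b=0$, equation~\eqref{eq:sextic} gives
\[
(v_1,v_2,v_3)=(k'-4\sigma c,\ -2a^2k',\ a^4k'),\qquad k'=k\sigma^3/P_0.
\]
These are the values of $r^{-i}U_i$ given by~\eqref{eq:LK}. For general $b$, both triples are obtained from their values at $b=0$ by
\[
(v_1,v_2,v_3)\mapsto(v_1+3b,\ v_2+2bv_1+3b^2,\ v_3+bv_2+b^2v_1+b^3).
\]
This proves the claim. In our family $O(0)=8$, so we can take $\theta=\int_0^{y_-}4\ell^4\,dy/O\in\sigma\cO$.
\end{proof}

\begin{proof}[Proof of lemma~\ref{lemma:volume}]
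Adjoin $k^{\pm1/4}$. Replacing $(u,\ell,k)$ by $(ku,k^{1/4}\ell,1)$ preserves $L$ and $K$, and multiplies $s$ by $k^{1/2}$ at both critical points. So we may assume $k=1$.

Consider the $7$-dimensional vector space of pairs $(P,\ell)$. Let $\mathrm{vol}'$ be the contraction of its standard volume form with the generators of the three flows
\[
(P,\ell)\mapsto\big(P(y+\epsilon),\ell(y+\epsilon)\big),\quad\big(P(e^\epsilon y),e^\epsilon\ell(e^\epsilon y)\big),\quad(e^{4\epsilon}P,e^{3\epsilon}\ell).
\]
Let $\ell_1=\ell_0\tau$ be the leading coefficient of $\ell$, and let $\mathfrak d$ be $\ell_1^4$ times the value of $P'$ at the zero of $\ell$. We claim that on the space of pairs $(P,\ell)$ with a chosen critical point $y_0$,
\begin{equation}\label{eq:volume}
s\,\delta^{-2}\,dL\wedge dU=\mathrm{const}\cdot c\,\mathfrak d^{-2}\,\mathrm{vol}'.
\end{equation}
The right-hand side does not depend on $y_0$, so this implies the lemma.

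We use the coordinates $y_0,P_0,\sigma,a,c,\ell_0,\ell_1$. The three flows preserve $L$ and $K$, so both sides of~\eqref{eq:volume} vanish on their generators. It is therefore enough to compare the two sides on the transversal subspace $dy_0=da=d\ell_0=0$. Put $\varpi=dP_0\wedge d\sigma\wedge dc\wedge d\ell_1$. The volume form is $\pm2\sigma\,dy_0\wedge da\wedge d\ell_0\wedge\varpi$, so on this subspace $\mathrm{vol}'=\pm10\,\sigma a\ell_0\,\varpi$.

For the left-hand side, $dL\wedge dU=dL\wedge dK_1\wedge dK_2\wedge dK_3$, where
\begin{gather*}
K_1=r(3a^2-4\sigma c+\sigma^3/P_0),\qquad K_2=r^2a^2(3a^2-8\sigma c),\\
K_3=r^3a^4(a^2-4\sigma c).
\end{gather*}
On the same subspace,
\begin{gather*}
dK_2\wedge dK_3=-32\,r^5a^6\sigma c\;d\log r\wedge d(\sigma c),\\
d\log r\wedge d\log(\sigma^3/P_0)=5\,d\log P_0\wedge d\log\sigma,
\end{gather*}
and $\partial L/\partial\ell_1=-2r\sigma a/\ell_0$. Hence
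\[
dL\wedge dU=\pm320\,\frac{r^7a^7\sigma^5c}{P_0^2\,\ell_0}\,\varpi.
\]
Finally,
\[
\delta=-4r^3\sigma^2a^3\,\tau\,(2\sigma\tau^2-3a\tau+4c)=4r^3\sigma^2a^3\,\mathfrak d/\ell_0^4.
\]
So the left-hand side of~\eqref{eq:volume} is $\pm20\,c\,\mathfrak d^{-2}\,\sigma a\ell_0\,\varpi$, as required.
\end{proof}

\begin{proof}[Proof of lemma~\ref{lemma:zeta}]
We work modulo $k$, so $x=u$ and $\omega_0=\ell\,dy$. At either critical point, equations~\eqref{eq:mpnu} hold with $\nu=0$ and
\[
m=2r\sigma a\tau,\qquad p=4r\sigma c,\qquad L+m=ra^2.
\]
The values of these expressions at $y_-$ and $y_+$ agree modulo $\sigma$. By the uniqueness in~\eqref{eq:mpnu}, the values at $y_-$ are $\varphi(m)$ and $\varphi(p)$. So it suffices to prove the stated formula for $\zeta$ at an arbitrary critical point.

Let $b$ be the square root of $a^2-4\sigma c$ congruent to $a$ modulo $\sigma$. The other small solution of $u=u_0$ is $y_*=-2\sigma/(a+b)$, and $\beta=-\ell_0y_*(1+\tau y_*/2)$. Therefore
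\[
\zeta=\frac{r(a+b)^2}{4\big(1-\sigma\tau/(a+b)\big)^2}.
\]
We have $Z=(a+b)/(a-b)$. This gives $r(a+b)^2=pZ$ and $2ra(a+b)=p(Z+1)$. Hence $\sigma\tau/(a+b)=(1+t)/(Z+1)$, and the formula follows.
\end{proof}

\end{document}
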